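\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amscd}

\title{The stable range for the even-degree homology of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\G}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Ker}{\mathop{\mathrm{Ker}}\nolimits}

\begin{document}

\begin{abstract}
The integral homology of the mapping class group in degree $2k$ is known
to be stable from genus $3k+1$ on and to be unstable in genus $3k-1$.
We study the remaining genus $3k$. We prove that the kernel of the
stabilization map there is cyclic of order dividing $\gcd(k+1,10)$, and
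that its order is even whenever $k$ is odd. Thus the known range in
Harer's stability theorem is optimal in all degrees $d\equiv 2 \pmod 4$,
while it can be improved in all degrees $d\equiv 0\pmod 4$ with
$d\not\equiv 8\pmod{20}$. This gives the exact stable range in these
degrees, and in all even degrees after inverting $5$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Sigma_{g,1}$ be a compact connected oriented surface of genus $g$
with one boundary component, and let $\G_g$ be its mapping class group
relative to the boundary. Boundary connected sum with $\Sigma_{1,1}$
defines the {\it stabilization map} $\G_g\to\G_{g+1}$. Harer \cite{ha}
proved that it induces an isomorphism on $H_d$ when $g$ is large compared
with $d$. For $d\ge 1$, we write $g(d)$ for the least genus from which
all stabilization maps are isomorphisms on $H_d(\,\cdot\,;\Z)$.

The problem of finding $g(d)$ has a long history. Harer's bound was
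improved by Ivanov \cite{iv}, Boldsen \cite{bo} and Randal-Williams
\cite{rw}. The best known statement, in the form given by
Galatius--Kupers--Randal-Williams \cite{gkrw}, is
\begin{equation}\label{eq:harer}
H_d(\G_g,\G_{g-1})=0\qquad\text{for }3d<2g.
\end{equation}
Morita's relations among tautological classes \cite{mo2} show that the
slope $2/3$ cannot be improved, but they do not determine the constant
term. See \cite{bo}, Wahl's survey \cite{wa} and Harr--Vistrup--Wahl
\cite{hvw} for discussions of this gap. In even degrees, what is known is
$3k\le g(2k)\le 3k+1$, and $g(2k)=3k$ holds if and only if the group
\[K_k:=\Ker\bigl(H_{2k}(\G_{3k})\longrightarrow H_{2k}(\G_{3k+1})\bigr)\]
is trivial. This group is finite by \cite[Theorem B]{gkrw}, so that
rational characteristic classes do not see it. For $k=1$,
Korkmaz--Stipsicz \cite{ks} showed that it has order at most $2$. Sakasai
\cite{sa} proved that $K_1\cong\Z/2$, by mapping an abelian cycle of Dehn
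twists to the class of order $2$ which Stein \cite{st} had found in
$H_2(Sp(6,\Z))$.

We shall define classes $x_k\in K_k$, the first of which is the abelian
cycle of two Dehn twists, and prove the following
(Theorem \ref{thm:main}): {\it the group $K_k$ is generated by $x_k$, and
the order of $x_k$ divides $\gcd(k+1,10)$ and is even when $k$ is odd.}
Consequently
\[
g(d)=\begin{cases}
3d/2+1 & (d\equiv 2 \bmod 4),\\
3d/2 & (d\equiv 0\bmod 4,\ d\not\equiv 8\bmod 20).
\end{cases}
\]
For example, $H_4(\G_6)$ is already stable and $H_6(\G_9)$ is not. For
$d\equiv 8\pmod{20}$, we show that the kernel is $0$ or $\Z/5$, but we do
not decide which.

After fixing notation and quoting the results we need in Section
\ref{sec:stab}, we proceed as follows.
\begin{itemize}
\item Section \ref{sec:jac}: Construction of a map of ring spectra from
families of Jacobians
\item Section \ref{sec:odd}: Detection of $x_k$ for odd $k$ by Steenrod
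operations
\item Section \ref{sec:kernel}: An upper bound for $K_k$ and the main
theorem
\item Section \ref{sec:closed}: Closed surfaces and surfaces with more
boundary components
\end{itemize}
The argument of Section \ref{sec:odd} also shows that
$H_{2k+1}(\G_{3k+1},\G_{3k})\neq0$ for all $k$. It follows that the
vanishing range (\ref{eq:harer}) is sharp in every genus
(Corollary \ref{cor:sharp}).

Homology has integer coefficients unless others are indicated.

\section{Stabilization and secondary stabilization}\label{sec:stab}

Boundary connected sum $\oplus:\G_a\times\G_b\to\G_{a+b}$ makes the groups
$\G_g$ into a strict monoidal groupoid, and this groupoid has a braiding
$\beta_{a,b}$ (see \cite[Section 3]{gkrw}). Hence the normalized chains
\[R:=\bigoplus_{g\ge0}C_\ast(B\G_g)\]
form an associative differential algebra, bigraded by genus and degree.
Its homology $H_{g,d}(R)=H_d(\G_g)$ is graded commutative with respect to
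$d$. Let $\sigma\in R_{1,0}$ be the base point. For $r\ge1$, define a left
$R$-module by
\[R/\sigma^r:=R\oplus R\,\ep_r,\qquad
d(x\ep_r)=(dx)\ep_r+(-1)^{|x|}x\sigma^r,\]
where $\ep_r$ has bidegree $(r,1)$. Then
$H_{g,d}(R/\sigma^r)=H_d(\G_g,\G_{g-r})$, where $B\G_g$ is empty for
$g<0$. We put $\ep:=\ep_1$.

By a {\it module map} we mean a map $F$ with $F(xm)=xF(m)$ and $dF=Fd$,
with no signs whatever the degree of $F$ is. The inclusion
$q:R\to R/\sigma$ and the projection $\partial:R/\sigma\to R$ given by
$\partial(x+x'\ep)=x'$ are module maps. They induce the long exact
sequences of the pairs $(\G_g,\G_{g-1})$.

\begin{thm}[Galatius--Kupers--Randal-Williams
{\cite[Theorems A and B]{gkrw}}]\label{thm:gkrw}\mbox{}
\begin{enumerate}
\item $H_{g,d}(R/\sigma)=0$ for $3d<2g$.
\item $H_{3k,2k}(R/\sigma)\cong\Z$ and
$H_{3k+2,2k+2}(R/\sigma)\otimes\Q\neq0$ for $k\ge0$.
\item There is a module map $\varphi:R/\sigma\to R/\sigma$ of bidegree
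$(3,2)$ such that $\varphi:H_{g-3,d-2}(R/\sigma)\to H_{g,d}(R/\sigma)$ is
surjective for $4d\le 3g-1$.
\end{enumerate}
\end{thm}

We fix one such $\varphi$. We also use the following computations in low
degrees.

\begin{thm}\label{thm:low}\mbox{}
\begin{enumerate}
\item $H_1(\G_1)\cong\Z$ and $H_1(\G_2)\cong\Z/10$ are generated by a
non-separating Dehn twist, and $H_1(\G_3)=0$ {\rm (see \cite{ko})}.
\item $H_2(\G_3)\cong\Z\oplus\Z/2$ and $H_2(\G_4)\cong\Z$
{\rm (\cite{ks}, \cite{sa})}. In particular $K_1\cong\Z/2$.
\item $H_3(\G_g)\cong\Z/12$ for $g\ge6$ {\rm (Ebert \cite{eb}, together
with (\ref{eq:harer}))}.
\end{enumerate}
\end{thm}

Put
\[\mu_k:=\varphi^k(1)\in H_{2k}(\G_{3k},\G_{3k-1}),\qquad
y_k:=\partial\mu_k\in H_{2k-1}(\G_{3k-1}).\]
By Theorem \ref{thm:gkrw}, the class $\mu_k$ generates an infinite cyclic
group, which is all of $H_{3k,2k}(R/\sigma)$. Hence $y_k$ generates the
kernel of the stabilization on $H_{2k-1}(\G_{3k-1})$. In particular $y_1$
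generates $H_1(\G_2)$, so that there is $\lambda\in H_2(\G_3)$ with
$q(\lambda)=10\mu_1$. Since $\varphi$ is a module map, we have
\begin{equation}\label{eq:lambda}
q(\lambda^k)=10^k\mu_k .
\end{equation}

As $H_1(\G_2,\G_1)=0$, we can lift $\mu_1$ to a class
$\rho\in H_2(\G_3,\G_1)$. Let $\tau\in H_1(\G_1)$ be the boundary of
$\rho$. Then $\tau\sigma=y_1$, and therefore $\tau$ is an odd multiple of
the class of a Dehn twist. For $k\ge1$, we define
\[x_k:=\partial(\tau\mu_k)=\tau y_k\in K_k .\]
Thus $x_1=\tau^2\sigma$ is an odd multiple of the abelian cycle of two
Dehn twists supported on different handles.

\section{A map of ring spectra defined by Jacobians}\label{sec:jac}

Families of Jacobians were used by Morita \cite{mo1} to obtain relations
among rational characteristic classes. Here we regard them as framed
manifolds, so as to keep track of torsion.

Put $V_g:=H^1(\Sigma_{g,1},\partial\Sigma_{g,1};\mathbb R)$ and let $J_g$
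be the quotient torus of $V_g$ by the integral lattice. Let $X_g$ be the
suspension spectrum of the Thom space of the flat bundle $V_g$ over
$B\G_g$, and put $X_g:=\ast$ for $g<0$. Since $V_a\oplus V_b=V_{a+b}$, the
wedge $X:=\bigvee_gX_g$ is an $A_\infty$ ring spectrum. We also write
$\sigma\in\pi_2(X_1)$ for the inclusion of a fiber, and we denote by
$(X/\sigma^r)_g$ the cofiber of the right multiplication
$\sigma^r:\Sigma^{2r}X_{g-r}\to X_g$. The Thom isomorphisms
\[H_{2g+d}(X_g)\cong H_d(\G_g),\qquad
H_{2g+d}((X/\sigma^r)_g)\cong H_d(\G_g,\G_{g-r})\]
respect products and boundary maps. We use them as identifications.

Let $E:=\Sigma^\infty BU_+$ with the product given by Whitney sum. Let
$\mathcal J_g$ be the homotopy orbit space of $J_g$ under $\G_g$, and put
$\mathcal J:=\coprod_g\mathcal J_g$. We define a map of $A_\infty$ ring
spectra
\[f:X\longrightarrow\Sigma^\infty\mathcal J_+\longrightarrow E\]
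as follows.

The first map is the transfer. For a torus $J$ with Lie algebra $V$, Atiyah
duality identifies $\Sigma^\infty J_+$ with the spectrum of maps from $J$ to
$\Sigma^\infty S^V$, naturally for isomorphisms and products of tori. The
constant maps give $\Sigma^\infty S^V\to\Sigma^\infty J_+$. We apply this to
the tori $J_g$ and take homotopy orbits.

The second map is the index. The degree zero component of the space of maps
$(\Sigma_{g,1},\partial\Sigma_{g,1})\to(\mathbb{CP}^\infty,\ast)$ is
aspherical with the same fundamental group as $J_g$. So $\mathcal J_g$
classifies $\Sigma_{g,1}$-bundles equipped with a line bundle $L$ of
fiberwise degree zero, both trivialized near the boundary. The push-forward
of the compactly supported class $[L]-1$ along the fibers is a $K$-theory
class $\xi$ of rank zero. Its classifying map $\mathcal J\to BU$ is the
Pontryagin--Thom map to $\Omega^\infty(MTSO(2)\wedge\mathbb{CP}^\infty)$
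followed by an infinite loop map (compare Cohen--Madsen \cite{cm} and
Ebert--Randal-Williams \cite{erw}). Because $L$ is trivialized near the
boundary, the Pontryagin--Thom map takes juxtaposition of surfaces to
concatenation of Moore loops. Hence $\mathcal J\to BU$ is an $A_\infty$ map.

Concretely, an element of $\pi_{2g+d}(X_g)$ is represented by a closed
$d$-manifold $M$ over $B\G_g$ with a stable framing of $TM\oplus V_g$. The map
$f$ sends it to the total space of the $J_g$-bundle over $M$, with the
induced framing and with the class $\xi$.

Put $s:=f(\sigma)\in\pi_2(E)$. Then $f$ induces maps
$(X/\sigma^r)_g\to E/s^r$, also denoted by $f$. They are compatible with
left multiplication and with change of $r$. Recall that
$H_\ast(E)=\Z[b_1,b_2,\ldots]$ with $|b_i|=2i$, and that the monomials in
the $b_i$ are dual to the monomial symmetric functions in the Chern roots.
Let $\nu\in\pi_3^s\cong\Z/24$ be the Hopf map.

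\begin{lem}\label{lem:genus1}\mbox{}
\begin{enumerate}
\item The Hurewicz image of $s$ is $\pm b_1$. Hence
$H_\ast(E/s^r)=\Z[b_1,b_2,\ldots]/(b_1^r)$.
\item If $\tilde\tau\in\pi_3(X_1)$ has Hurewicz image $\tau$, then
$f(\tilde\tau)$ is the image of an odd multiple of $\nu$ under the unit
$\pi_3^s\to\pi_3(E)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On $J_1\times\Sigma_{1,1}$ we have
$c_1(L)=\alpha_1\gamma_1+\alpha_2\gamma_2$ for bases $\{\alpha_i\}$ of
$H^1(J_1)$ and $\{\gamma_i\}$ of $H^1(\Sigma_{1,1},\partial\Sigma_{1,1})$.
By the Riemann--Roch formula, $c_1(\xi)$ is the fiber integral of
$c_1(L)^2/2$, which is $\pm\alpha_1\alpha_2$.

(2) The reduced group $\pi_3^s(BU)$ is trivial, since the top cell of
$\mathbb{CP}^2\subset BU$ kills $\eta$ on the only $2$-cell. So the unit
$\pi_3^s\to\pi_3(E)$ is an isomorphism. The kernel of the Hurewicz map on
$\pi_3(X_1)$ is generated by $\sigma\eta$. Its image in $\pi_3^s$ is killed
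by $2$, so it is an even multiple of $\nu$. It therefore suffices to treat
one lift of a generator of $H_1(\G_1)$.

Let $S\to D^2$ be an elliptic fibration with a section and with exactly one
singular fiber, which has one node. Its boundary $N$ is the $J_1$-bundle
over the circle whose monodromy is a Dehn twist. We trivialize the complex
bundle $TS|_N$ by the coordinate vector field of $D^2$ and the vertical
vector field dual to a generator of the relative dualizing sheaf. The
vertical field is translation invariant, so this framed manifold is the
image under $f$ of a lift of a generator. The induced trivialization of the
canonical bundle extends over $S$, so that $c_1(S,N)=0$. One vector field of
the frame is tangent to $N$, so that $c_2(S,N)=\chi(S)=1$. By the formula of
Conner--Floyd \cite{cf}, the complex $e$-invariant of $N$ is, up to sign, the
relative Todd number $(c_1^2+c_2)/12=1/12$. Since $\nu$ has complex
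$e$-invariant $\pm1/12$, the class of $N$ is an odd multiple of $\nu$.
\end{proof}

The manifold $N$ is a Heisenberg nilmanifold. The $e$-invariants of such
manifolds were computed by Deninger--Singhof \cite{ds}.

By Theorem \ref{thm:gkrw} (1) and the Hurewicz theorem, the classes $\rho$
and $\mu_k$ have unique lifts
\[\tilde\rho\in\pi_8((X/\sigma^2)_3),\qquad
\tilde\mu_k\in\pi_{8k}((X/\sigma)_{3k}).\]
From now on, $\tilde\tau\in\pi_3(X_1)$ is the boundary of $\tilde\rho$, and
$t:=f(\tilde\tau)\in\pi_3^s$. By Lemma \ref{lem:genus1} (2), the operation
$\Sq^4$ is non-trivial on the mapping cone of $t$.

\begin{lem}\label{lem:mu}
The coefficient of $b_2^{2k}$ in
$f_\ast(\mu_k)\in H_{8k}(E/s)\subset\Z[b_2,b_3,\ldots]$ is odd.
\end{lem}

\begin{proof}
Since $f_\ast$ is a ring homomorphism and $H_\ast(E/s)$ is torsion-free,
(\ref{eq:lambda}) gives $f_\ast(\mu_k)=f_\ast(\mu_1)^k$. The class
$f_\ast(\mu_1)$ is a combination of $b_2^2$ and $b_4$. So we may assume
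$k=1$.

The boundary of $f(\tilde\rho)\in\pi_8(E/s^2)$ is the image of $t$ under
the unit. Comparing cofiber sequences, we obtain a map
$S^4\cup_te^8\to E$ which extends $s^2$ and induces $\pm f(\tilde\rho)$ on
the quotients. Let $z\in H_8(E)$ be the image of the top cell. Then
$z\equiv\pm f_\ast(\mu_1)$ modulo $b_1$. Modulo $2$, the class
$\Sq^4c_2=c_2^2$ is the monomial symmetric function dual to $b_2^2$, and
\[\langle\Sq^4c_2,z\rangle=\langle c_2,b_1^2\rangle=1 .\qedhere\]
\end{proof}

\section{The classes $x_k$ for odd $k$}\label{sec:odd}

In this section, cohomology has coefficients in $\F$. We fix $k\ge1$ and
put $n:=2k$.

The monomial symmetric functions with exactly $n$ parts span a submodule of
$H^\ast(BU)$ over the Steenrod algebra. This is the summand corresponding
to $MU(n)$ in Snaith's splitting \cite{sn}. We identify it, by restriction
to $BU(n)$, with the ideal generated by $c_n$ in $\F[c_1,\ldots,c_n]$. All
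products below are taken in this polynomial ring. Put
\[W_j:=c_jc_n,\]
where $c_0=1$, and $c_j=0$ for $j<0$ or $j>n$. By Lemma \ref{lem:genus1}
(1), the submodule $H^\ast(E/s^r)\subset H^\ast(BU)$ is concentrated in
even degrees and is spanned by the monomial symmetric functions having
fewer than $r$ parts equal to $1$. In particular it contains all multiples
of $W_j$ for $j>n-r$. Thus we have the classes
\begin{align*}
A&:=W_n, & B&:=c_1W_n &&\text{in }H^\ast(E/s),\\
Y&:=W_{n-2}, & D&:=c_1^2W_{n-2}+c_1W_{n-1} &&\text{in }H^\ast(E/s^3),\\
Z&:=c_1W_{n-4} && &&\text{in }H^\ast(E/s^5).
\end{align*}
The degrees of $A,B,Y,D,Z$ are $8k$, $8k+2$, $8k-4$, $8k$, $8k-6$
respectively.

\begin{lem}\label{lem:wu}\mbox{}
\begin{enumerate}
\item $\Sq^4A+\Sq^2B=0$.
\item If $k$ is odd, then
\[A=\Sq^4Y+D,\qquad B=\Sq^4\Sq^2Y+\Sq^2(c_1^2Y),\qquad D=\Sq^4\Sq^2Z .\]
\end{enumerate}
\end{lem}

\begin{proof}
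The Wu and Cartan formulas give
\[\Sq^2W_j=(j-1)W_{j+1},\qquad
\Sq^4W_j=c_1^2W_j+c_1W_{j+1}+\tbinom{j-1}{2}W_{j+2}.\]
Hence $\Sq^4A=c_1^2W_n=\Sq^2B$, which is (1). Suppose that
$n\equiv2\pmod4$. Then
\begin{align*}
\Sq^4Y&=c_1^2W_{n-2}+c_1W_{n-1}+W_n, &\Sq^2Y&=W_{n-1},\\
\Sq^4W_{n-1}&=c_1^2W_{n-1}+c_1W_n, &\Sq^2(c_1^2Y)&=c_1^2W_{n-1},
\end{align*}
and the first two equalities follow. If $n=2$, then $D=Z=0$. If $n\ge6$,
then $\Sq^2Z=c_1^2W_{n-4}+c_1W_{n-3}$, and the third equality follows from
\[\Sq^4(c_1^2W_{n-4})=c_1^3W_{n-3},\qquad
\Sq^4(c_1W_{n-3})=c_1^3W_{n-3}+D .\qedhere\]
\end{proof}

For $r=1,3,5$, put $P_r:=(X/\sigma^r)_{3k+1}$ and let $C_r$ be the cofiber
of $f:P_r\to E/s^r$. There are compatible maps $P_5\to P_3\to P_1$ and
$C_5\to C_3\to C_1$. By Theorem \ref{thm:gkrw} (1), we have $H^d(P_r)=0$
for $d\le N_r$, where
\[N_1=8k+2,\qquad N_3=8k+1,\qquad N_5=8k-1 .\]
The exact sequence
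\[H^{d-1}(E/s^r)\to H^{d-1}(P_r)\xrightarrow{\ \delta\ }H^d(C_r)
\to H^d(E/s^r)\to H^d(P_r)\]
now shows the following.
\begin{itemize}
\item[(i)] The map $H^d(C_r)\to H^d(E/s^r)$ is bijective for $d\le N_r$ and
injective for $d=N_r+1$. In particular $H^d(C_r)=0$ for odd $d\le N_r+1$.
\item[(ii)] The map $\delta:H^{8k+3}(P_r)\to H^{8k+4}(C_r)$ is injective.
\end{itemize}
When a class has a unique lift to $C_r$ by (i), we denote this lift by a
hat. By Lemma \ref{lem:wu} (1) and (ii), there is a unique class
\[\theta_k\in H^{8k+3}(P_1)=H^{2k+1}(\G_{3k+1},\G_{3k};\F)\quad
\text{with}\quad\delta\theta_k=\Sq^4\widehat A+\Sq^2\widehat B .\]
This is a functional Steenrod operation.

\begin{lem}\label{lem:value}
For every $k\ge1$, we have $\langle\theta_k,\tau\mu_k\rangle=1$.
\end{lem}

\begin{proof}
The class $\tau\mu_k$ is the Hurewicz image of
$\gamma:=\tilde\tau\tilde\mu_k\in\pi_{8k+3}(P_1)$. Since $f$ respects left
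multiplication, $f\circ\gamma$ is the composite
\[S^{8k+3}\xrightarrow{\ t\ }S^{8k}\xrightarrow{f(\tilde\mu_k)}E/s .\]
We obtain a map of cofibers $S^{8k}\cup_te^{8k+4}\to C_1$. The class $A$ is
dual to $b_2^{2k}$, so $\widehat A$ pulls back to the generator in degree
$8k$ by Lemma \ref{lem:mu}. The class $\widehat B$ pulls back to $0$ for
degree reasons. Hence $\delta\theta_k$ pulls back to the generator in degree
$8k+4$, which means that $\gamma^\ast\theta_k\neq0$.
\end{proof}

\begin{lem}\label{lem:vanish}
If $k$ is odd, then $\theta_k$ maps to $0$ in $H^{2k+1}(\G_{3k+1};\F)$.
\end{lem}

\begin{proof}
We use the Adem relations
\begin{gather*}
\Sq^4\Sq^4=\Sq^6\Sq^2+\Sq^7\Sq^1,\qquad\Sq^2\Sq^4=\Sq^6+\Sq^5\Sq^1,\\
\Sq^2\Sq^2=\Sq^3\Sq^1 .
\end{gather*}
First we pull back to $C_3$. By (i), the classes $Y$, $D$ and
$Y':=c_1^2Y$ lift uniquely, and the first two equalities of Lemma
\ref{lem:wu} (2) hold for the lifts. Also $\Sq^1$ vanishes on all classes
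of even degree at most $8k$. Therefore, in $H^{8k+4}(C_3)$,
\begin{align*}
\delta\theta_k&=\Sq^4\Sq^4\widehat Y+\Sq^4\widehat D
+\Sq^2\Sq^4\Sq^2\widehat Y+\Sq^2\Sq^2\widehat{Y'}\\
&=\Sq^6\Sq^2\widehat Y+\Sq^4\widehat D+\Sq^6\Sq^2\widehat Y
=\Sq^4\widehat D .
\end{align*}
Next we pull back to $C_5$. By (i), the class $Z$ lifts, and
$\widehat D=\Sq^4\Sq^2\widehat Z$ holds because its degree is $N_5+1$. Here
$\Sq^1$ vanishes on $\widehat Z$ and on $\Sq^2\widehat Z$. Therefore, in
$H^{8k+4}(C_5)$,
\[\delta\theta_k=\Sq^4\Sq^4\Sq^2\widehat Z=\Sq^6\Sq^2\Sq^2\widehat Z=0 .\]
By (ii), the pull-back of $\theta_k$ to $P_5$ is $0$. The map
$X_{3k+1}\to P_1$ factors through $P_5$, and the lemma follows.
\end{proof}

\begin{thm}\label{thm:odd}
If $k$ is odd, then no odd multiple of $x_k$ is $0$.
\end{thm}

\begin{proof}
Suppose that $mx_k=\partial(m\tau\mu_k)=0$. Then $m\tau\mu_k$ comes from
$H_{2k+1}(\G_{3k+1})$, and $\theta_k$ vanishes on it by Lemma
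\ref{lem:vanish}. By Lemma \ref{lem:value}, the integer $m$ is even.
\end{proof}

Lemma \ref{lem:value} holds for even $k$ as well. Combining it with Theorem
\ref{thm:gkrw} (1), (2) and $H_1(\G_1)\cong\Z$, we obtain the following.

\begin{cor}\label{cor:sharp}
For every $g\ge1$, the least $d$ with $H_d(\G_g,\G_{g-1})\neq0$ is
$\lceil 2g/3\rceil$.
\end{cor}

\section{The kernel of the stabilization map}\label{sec:kernel}

We now bound $K_k$ from above. The first lemma is a Leibniz rule for the
powers of $\varphi$.

\begin{lem}\label{lem:leibniz}
For every $i\ge1$, there are a class $u_i\in H_{2i-1}(\G_{3i-2})$ and an
integer $n_i\equiv i\pmod{10}$ such that
\[u_i\sigma=y_i,\qquad q(u_i)=n_i\,\tau\mu_{i-1}.\]
\end{lem}

\begin{proof}
We also write $\tau$ for a cycle representing $\tau$. We first prepare three
chains $r$, $h$ and $v$.

Since $\partial\mu_1=\tau\sigma$, we may change $\varphi$ by a homotopy so
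that $\partial\varphi(1)=\tau\sigma$ as a chain. Put
$p:=\partial\varphi(\ep)$, so that $dp=\sigma\tau\sigma$. Then
$\sigma p+\sigma^2\tau\ep$ is a cycle of bidegree $(4,2)$ in $R/\sigma$. By
Theorem \ref{thm:gkrw} (1), it is the boundary of some chain $w+r\ep$. That
is,
\begin{equation}\label{eq:r}
dr=\sigma^2\tau,\qquad\sigma p=r\sigma+dw .
\end{equation}

The braiding $\beta_{1,1}$ gives a chain $h$ with
$dh=\sigma\tau-\tau\sigma$. Define a module map $T:R/\sigma\to R/\sigma$ by
$T(1)=\tau$ and $T(\ep)=h-\tau\ep$. It is the map of mapping cones obtained
by inserting $\tau$ in the second variable of the square
\[\begin{CD}
\G_{g-1}\times\G_1 @>{\oplus}>> \G_g\\
@V{(\,\cdot\,\oplus1)\times\mathrm{id}}VV @VV{\cdot\,\oplus1}V\\
\G_g\times\G_1 @>{\oplus}>> \G_{g+1},
\end{CD}\]
which commutes up to conjugation by $\mathrm{id}\oplus\beta_{1,1}$. If we
replace the horizontal arrows by $(\gamma,\gamma')\mapsto\gamma'\oplus\gamma$,
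then the square commutes strictly and gives left multiplication by $\tau$.
The hexagon identity
$\beta_{g,1}=(\beta_{g-1,1}\oplus\mathrm{id})(\mathrm{id}\oplus\beta_{1,1})$
says that $\beta_{g-1,1}$ and $\beta_{g,1}$ form an isomorphism between these
two squares. Hence $T(z)=\tau z$ for every homology class $z$ of even
degree.

The chain $v:=r-\sigma h+\sigma\tau\ep$ is a cycle of bidegree $(3,2)$, so
its class is $c\mu_1$ for some integer $c$. Applying $\partial$, we get
$cy_1=y_1$. Thus $c\equiv1\pmod{10}$.

We now argue by induction, starting from $u_1:=\tau$ and $n_1:=1$. Let $b$
be a cycle representing $u_i$. Then $\mu_i$ is represented by a cycle of the
form $a+b\sigma\ep$, where $da=b\sigma^2$. By (\ref{eq:r}), the chain
$a\tau+br$ is a cycle, and we let $u_{i+1}$ be its class. The class
$y_{i+1}$ is represented by
\[\partial\varphi(a+b\sigma\ep)=a\tau\sigma+b\sigma p
=(a\tau+br)\sigma-d(bw),\]
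so that $u_{i+1}\sigma=y_{i+1}$. In $R/\sigma$ we have
$a\tau+br=T(a+b\sigma\ep)+bv$. Hence
\[q(u_{i+1})=\tau\mu_i+c\,u_i\mu_1=\tau\mu_i+c\,\varphi(q(u_i))
=(1+cn_i)\,\tau\mu_i ,\]
and we can take $n_{i+1}:=1+cn_i$.
\end{proof}

\begin{lem}\label{lem:order}
We have $10x_k=0$ and $(k+1)x_k=0$. Moreover
\begin{equation}\label{eq:product}
u_iu_j\sigma=i\,x_{i+j-1}\qquad(i,j\ge1).
\end{equation}
\end{lem}

\begin{proof}
The first equality follows from $x_k=\tau u_k\sigma=y_1u_k$. Applying the
module map $\partial\varphi^j$ to $q(u_i)=n_i\tau\mu_{i-1}$, we get
$u_iy_j=n_ix_{i+j-1}$, which is (\ref{eq:product}). Since $u_1$ and $u_k$
have odd degrees, they anticommute. Hence
$kx_k=u_ku_1\sigma=-u_1u_k\sigma=-x_k$.
\end{proof}

To see that $x_k$ generates $K_k$, we need one more fact in degree $3$.

\begin{lem}\label{lem:H3}
The map $H_3(\G_3)\to H_3(\G_6)$ is surjective.
\end{lem}

\begin{proof}
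Put $\zeta:=e^{2\pi i/12}$. The curve $y^2=x^7-x$ has genus $3$. Its
automorphism $(x,y)\mapsto(\zeta^2x,\zeta y)$ fixes the origin, and so it
gives a subgroup $\Z/12$ of the mapping class group $\G_3^1$ of a closed
surface with one marked point. The eigenvalues on the holomorphic forms
$x^jdx/y$ $(j=0,1,2)$ are $\zeta,\zeta^3,\zeta^5$. Hence the representation
of $\Z/12$ on the first complex cohomology has
$c_2=-(1+9+25)\omega^2=\omega^2$, where $\omega$ generates $H^2(\Z/12;\Z)$.
The class $c_2\in H^4(GL_{12}(\Z);\Z)$ is torsion, being a Chern class of a
flat bundle. It therefore comes from a homomorphism
$H_3(GL_{12}(\Z))\to\Q/\Z$, and this homomorphism is injective on
$H_3(\Z/12)\cong\Z/12$.

The group $\G_3$ is a central extension of $\G_3^1$ by $\Z$, and
$H_1(\G_3^1)=0$. By the Gysin sequence, $H_3(\G_3)\to H_3(\G_3^1)$ is
surjective. So some class in $H_3(\G_3)$ has an image of order $12$ in
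$H_3(GL_{12}(\Z))$. This map factors through $H_3(\G_6)\cong\Z/12$, which
proves the lemma.
\end{proof}

\begin{lem}\label{lem:cyclic}
The group $K_k$ is generated by $x_k$.
\end{lem}

\begin{proof}
For $k=1$, this follows from Theorems \ref{thm:low} (2) and \ref{thm:odd}.
Consequently $H_{4,3}(R/\sigma)$ is generated by $\tau\mu_1$ and
$q(H_3(\G_4))$. Let $k\ge2$. By Theorem \ref{thm:gkrw} (3), the map
\[\varphi^{k-1}:H_{4,3}(R/\sigma)\longrightarrow H_{3k+1,2k+1}(R/\sigma)\]
is surjective. Applying $\partial$, we see that $K_k$ is generated by $x_k$
and the classes $zy_{k-1}$ with $z\in H_3(\G_4)$.

The kernel of $H_3(\G_5)\to H_3(\G_6)$ is generated by $y_2$. So by Lemma
\ref{lem:H3}, we can write $z\sigma=z'\sigma^2+my_2$ with $z'\in H_3(\G_3)$
and $m\in\Z$. Using $\sigma y_{k-1}=0$ and (\ref{eq:product}), we obtain
\[zy_{k-1}=z\sigma u_{k-1}=z'\sigma y_{k-1}+m\,u_2u_{k-1}\sigma=2m\,x_k .
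\qedhere\]
\end{proof}

Theorem \ref{thm:odd} and Lemmas \ref{lem:order} and \ref{lem:cyclic}
together give our main result.

\begin{thm}\label{thm:main}
For every $k\ge1$, the kernel $K_k$ of
$H_{2k}(\G_{3k})\to H_{2k}(\G_{3k+1})$ is the cyclic group generated by
$x_k$, and
\[K_k\cong\begin{cases}
\Z/2 & (k\text{ odd},\ k\not\equiv9\bmod10),\\
\Z/2\text{ or }\Z/10 & (k\equiv9\bmod10),\\
0 & (k\text{ even},\ k\not\equiv4\bmod10),\\
0\text{ or }\Z/5 & (k\equiv4\bmod10).
\end{cases}\]
\end{thm}

\begin{cor}\label{cor:range}
We have $g(2k)=3k+1$ if $k$ is odd, and $g(2k)=3k$ if $k$ is even and
$k\not\equiv4\pmod{10}$. For homology with coefficients in $\Z[1/5]$, the
same holds without the exception.
\end{cor}

\begin{proof}
By (\ref{eq:harer}), the map $H_{2k}(\G_g)\to H_{2k}(\G_{g+1})$ is
surjective for $g\ge3k$ and bijective for $g\ge3k+1$. For $g=3k-1$, its
cokernel is infinite by (\ref{eq:lambda}). For $g=3k$, its kernel is given
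by Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
We have not determined the $5$-primary part of $K_k$ when $5$ divides
$k+1$. The map $f$ cannot detect it, since $f(\tilde\tau)$ lies in a group
of order $24$.
\end{remark}

\section{Results for other surfaces}\label{sec:closed}

Let $\G_{g,r}$ be the mapping class group of a surface of genus $g$ with
$r\ge0$ boundary components, so that $\G_g=\G_{g,1}$. By the theorems of
Boldsen and Randal-Williams (see \cite[Theorems 1.1 and 1.2]{wa}), the maps
$\G_{g,r}\to\G_{g,r+1}$ for $r\ge1$, given by attaching a pair of pants, and
the map $\G_{g,1}\to\G_{g,0}$, given by attaching a disk, induce
isomorphisms on $H_d$ for $3d\le2g$. This range includes $(g,d)=(3k,2k)$.
Writing $\G_\infty$ for the colimit of the groups $\G_g$, we therefore have
the following.

\begin{thm}
For all $k\ge1$ and $r\ge0$, there is an exact sequence
\[0\longrightarrow K_k\longrightarrow H_{2k}(\G_{3k,r})\longrightarrow
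H_{2k}(\G_\infty)\longrightarrow0\]
with $K_k$ as in Theorem $\ref{thm:main}$. In particular, for the closed
surface of genus $3k$, the group $H_{2k}(\G_{3k,0})$ has an unstable element
of order $2$ if $k$ is odd, and it is stable if $k$ is even and
$k\not\equiv4\pmod{10}$.
\end{thm}

\end{document}
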